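\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\re}{\mathbb{R}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\Hit}{\operatorname{Hit}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cone}{\mathfrak c}

\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}{Theorem}

\begin{document}
\title{Positive Flags, Simple Curves and Limits of Typical Holonomies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{loftin07}, Loftin determined how fast the eigenvalues of the
holonomy of a convex $\mathbb{RP}^2$ surface grow along a ray of cubic
differentials, for those geodesic loops of the associated flat metric
which miss the zeros. Loftin--Tamburelli--Wolf \cite{ltw} and Reid
\cite{reid26} later treated all loops, and there are analogues for
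differentials of higher degree \cite{collier-li,ma}. These results
concern special families of Hitchin representations. Here we study the
holonomy of a \emph{typical} large representation into $\SL(n,\co)$,
around all simple closed curves at once.

Let $S$ be a closed oriented hyperbolic surface of genus $g>1$, let
$\Gamma=\pi_1(S)$, and let $|\gamma|$ be the length of the closed
geodesic of $\gamma\in\Gamma$. The character variety $X_n$ of
representations $\Gamma\to\SL(n,\co)$ has complex dimension
$N=(2g-2)(n^2-1)$. Goldman's symplectic form \cite{goldman84} defines a
measure $\vol$ on it, invariant under the mapping class group. Fix a
finite set of elements $\gamma_1,\dots,\gamma_m$ whose traces generate
the coordinate ring of $X_n$, and put
$$h(\rho)=\max\big(0,\ \max_i\log|\tr\rho(\gamma_i)|\big),\qquad
B_R=\{\rho\in X_n: h(\rho)\le R\}.$$
Let $\Omega_n\subset X_n$ be the set of \emph{simple Borel Anosov}
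representations. These satisfy the Borel Anosov condition uniformly
along simple closed geodesics (see Section \ref{boundary}). We write
$\xi_1\ge\dots\ge\xi_n$ for the moduli of the eigenvalues of a matrix,
and $\sigma_1\ge\dots\ge\sigma_n$ for its singular values.

\begin{thm}\label{main}
Let $n\ge3$. Then $R^{-N}\vol(B_R)$ has a finite positive limit, and
$$\lim_{R\to\infty}\frac{\vol(\Omega_n\cap B_R)}{\vol(B_R)}=1.$$
Moreover, for every $\delta>0$ there is $c>0$ such that, for all large
$R$, a proportion at least $1-\delta$ of the representations in $B_R$
satisfy
$$\log\frac{\xi_k(\rho(\gamma))}{\xi_{k+1}(\rho(\gamma))}\ \ge\
cR\,|\gamma|$$
for every simple closed curve $\gamma$ and every $k=1,\dots,n-1$.
\end{thm}

\begin{cor}\label{main-cor}
For $n\ge3$, the mapping class group acts properly discontinuously on
an open subset of $X_n$ of asymptotic density one. Every irreducible
representation in this subset has proper energy function on
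Teichm\"uller space, and so admits an equivariant branched minimal
surface in $\SL(n,\co)/\mathbf{SU}(n)$.
\end{cor}

This is a phenomenon of higher rank. For $n=2$ the linear lower bound
fails: a ray of representations tends to a measured lamination, and
along simple curves close to that lamination the growth rate per unit
length is arbitrarily small.

Loftin's formula suggests why $n\ge3$ should be different. Along a flat
geodesic in the direction $\theta$, his three growth rates are
proportional to $\cos(\theta+2\pi j/3)$, and two of them coincide
exactly when $3\theta\in\pi\mathbb Z$. For a generic cubic
differential, a long trajectory in such a direction crosses itself, so
a simple curve cannot follow it. There is no flat metric to use in
general rank, and we work with total positivity instead. We show that
if two growth rates agree along a geodesic lamination, then the
invariants of a nearby \emph{finite} lamination satisfy an exact linear
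relation. Only countably many such relations exist, and each has
measure zero. A finite criterion then carries the result from Hitchin
representations to all complex ones.

We do not show that a typical representation is Anosov, or that it is
discrete. It would be interesting to know the density of the discrete
representations, and to extend Theorem \ref{main} to the components of
real character varieties.

\section{The boundary of the character variety and the mapping class
group}\label{boundary}

Fix $o\in\tilde S$ and let $r_0=\operatorname{diam}S+1$. A
representation $\rho$ is simple Borel Anosov if there are $c,C>0$ with
\begin{equation}\label{simple-def}
\log\frac{\sigma_k}{\sigma_{k+1}}\big(\rho(\gamma^{-1}\gamma')\big)\ge
c\,d(\gamma o,\gamma'o)-C\qquad(1\le k<n)
\end{equation}
whenever $\gamma o$ and $\gamma'o$ lie within $r_0$ of the same lift of
a simple closed geodesic. By Bochi--Gourmelon \cite{bg}, this says that
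the flat bundle has dominated splittings of all ranks over the closure
of the simple closed orbits of the geodesic flow. The notion is due to
Tholozan--Wang \cite{tw}, who modelled it on Minsky's primitive
stability \cite{minsky}. They prove that such representations form an
open set on which the mapping class group acts properly discontinuously
\cite[Proposition 1.2]{tw}.

The problem of deciding where the action on a character variety is
proper, and where it is chaotic, was put forward by Goldman
\cite{goldman06}; see Canary's survey \cite{canary}. For $n=2$,
quasi-Fuchsian space is a maximal connected domain of discontinuity
\cite{souto-storm}. In higher dimensions, simple Anosov representations
which are not Anosov were found in $\SL(2d,\co)$, $d\ge2$, by
Tholozan--Wang, and in $\mathbf{PU}(2,1)$ by Remfort-Aurat
\cite{remfort}; see also Minsky--Wang \cite{minsky-wang}. These
constructions describe neighborhoods of particular representations.
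Theorem \ref{main} instead describes almost all of $X_n$ near infinity.

Growth rates of eigenvalues are the points of the boundaries
constructed by Morgan--Shalen \cite{ms} and Parreau \cite{parreau12}.
We use their idea that such a point is a valuation. For $n=3$ and
punctured surfaces, Parreau \cite{parreau22} computed growth rates from
the valuations of Fock--Goncharov coordinates in certain cones. We also
use the idea of studying limits of Hitchin representations through
positive cross ratios and geodesic currents, which is developed by
Martone--Zhang \cite{mz}, Burger--Iozzi--Parreau--Pozzetti \cite{bipp}
and Reid \cite{reid25}.

\section{Hitchin representations and positive flags}\label{flags}

Let $\Hit_n$ be the Hitchin component. By Labourie \cite{labourie06}
and Fock--Goncharov \cite{fg}, each $\rho\in\Hit_n$ has an equivariant
positive map from the circle $\partial=\partial\tilde S$ to the
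complete flags in $\re^n$. We denote the flag at $x$ by
$x^1\subset\dots\subset x^{n-1}$, and we also write $x^i$ for an
$i$-vector spanning the subspace $x^i$. For distinct points and
$a+b+c=n$, the determinant $[x^ay^bz^c]$ is nonzero.

Let $(x,y)$ be the oriented geodesic from $x$ to $y$. Its \emph{sides}
are the two components of $\partial\setminus\{x,y\}$. A basis is
\emph{adapted} to $(x,y)$ if $y^i=\langle e_1,\dots,e_i\rangle$ and
$x^i=\langle e_{n-i+1},\dots,e_n\rangle$. For $z\ne x,y$, let $U(z)$ be
the lower unipotent matrix taking the flag $y$ to the flag $z$. Let
$V(z)$ be the upper unipotent matrix taking $x$ to $z$.

Positivity has the following meaning. For either side, the signs of the
$e_i$ can be chosen so that
$$U(z),\quad U(z)^{-1}U(z'),\quad V(z'),\quad V(z')^{-1}V(z)$$
are totally positive unipotent matrices whenever $y,z,z',x$ occur in
this order along that side. Replacing $e_i$ by $(-1)^ie_i$ gives a
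positive basis for the other side. Put
$$p_k(z)=|U(z)_{k+1,k}|,\qquad q_k(z)=|V(z)_{k,k+1}|.$$
These entries add under multiplication. So along either side, $p_k$
increases from $y$ to $x$, and $q_k$ increases from $x$ to $y$.

\begin{lem}\label{plucker}
Let $x,z_1,z_2,y$ occur in this order along one side, where $z_1=x$ is
allowed. In a positive basis for this side, the Pl\"ucker coordinates
$W_I$ of $W=\pm z_1^a\wedge z_2^b$ are nonnegative, for a suitable
sign, and
$$W_{I\cup\{k\}}\le q_k(z_2)\,W_{I\cup\{k+1\}}\qquad(k,k+1\notin I).$$
\end{lem}

\begin{proof}
Call a multivector $s$-bounded if its coordinates are nonnegative and
satisfy the displayed inequalities with $s$ in place of $q_k(z_2)$.
Then $x^b$ is $0$-bounded, and wedging with $x^a$ preserves
$s$-boundedness.

Apply an elementary matrix $1+s'E_{j,j+1}$, with $s'>0$, to an
$s$-bounded multivector. If $j=k$, the result is $(s+s')$-bounded. If
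$j=k\pm1$, the left side of each inequality is unchanged and the right
side does not decrease. If $|j-k|\ge2$, each new inequality is a
positive combination of old ones. A totally positive upper unipotent
matrix is a product of such elementary matrices, and its $(k,k+1)$
entry is the sum of the parameters with $j=k$. Now write
$V(z_2)=V(z_1)V'$ and $W=\pm V(z_1)(V'x^b\wedge x^a)$.
\end{proof}

The lemma has a mirror image in which $x$ and $y$ are exchanged.
Applying both versions to $z^1=\sum c_ie_i$ gives
\begin{equation}\label{squeeze}
q_k(z)^{-1}\le|c_{k+1}/c_k|\le p_k(z).
\end{equation}

Next let $W$ be as in the lemma, of degree $n-c$. Let $w\ne x,y$, and
normalize $w^c=U(w)y^c$. For a subset $J\subset\{1,\dots,n\}$ with $c$
elements, put $n_j(J)=\min(c,j)-\#(J\cap\{1,\dots,j\})$. These integers
are nonnegative, and $n_c(J)\ge1$ unless $J=\{1,\dots,c\}$. Laplace
expansion gives
\begin{equation}\label{laplace}
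\frac{w^c\wedge W}{y^c\wedge W}=1+\sum_{J\ne\{1,\dots,c\}}s_J,\qquad
|s_J|\le\prod_j\big(p_j(w)\,q_j(z_2)\big)^{n_j(J)}.
\end{equation}
Here we have applied Lemma \ref{plucker} repeatedly to the coordinates
of $W$, and its mirror image to those of $w^c$. If $w$ and $z_2$ are on
opposite sides, then \emph{all $s_J$ are nonnegative}. Indeed, the
permutation sign of the term $J$ and the sign of the coordinate
$(w^c)_J$ are both $(-1)^{\sum_jn_j(J)}$.

A \emph{box} is the set $X\times Y$ of geodesics from $X$ to $Y$, where
$X$ and $Y$ are disjoint closed arcs. If $X=[x,z]$ and $Y=[y,w]$, with
$x,z,y,w$ in cyclic order, put
$$\beta_k(X\times Y)=
\frac{[w^kz^{n-k}]\,[y^kx^{n-k}]}{[y^kz^{n-k}]\,[w^kx^{n-k}]}.$$
This cross ratio is $\Gamma$-invariant, and it is multiplicative under
subdivision of boxes. It is the left side of (\ref{laplace}) for
$W=z^{n-k}$. Keeping only the term $J=\{1,\dots,k-1,k+1\}$, we find
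\begin{equation}\label{beta}
\beta_k([x,z]\times[y,w])\ge1+p_k(w)\,q_k(z).
\end{equation}
If $z$ and $w$ are on the same side and the two arcs are disjoint, the
left side of (\ref{laplace}) is $\beta_k([x,z]\times[w,y])^{-1}$.

\section{Bonahon and Dreyer's coordinates}

For $a,b,c\ge1$ with $a+b+c=n$, the triple ratios of three flags are
$$T_{abc}(x,y,z)=
\frac{[x^{a+1}y^bz^{c-1}]\,[x^ay^{b-1}z^{c+1}]\,[x^{a-1}y^{b+1}z^c]}
{[x^{a-1}y^bz^{c+1}]\,[x^ay^{b+1}z^{c-1}]\,[x^{a+1}y^{b-1}z^c]}.$$
If $y^i=e_1\wedge\dots\wedge e_i$, the middle term of (\ref{squeeze})
is
$$M_k(x,y;z)=\left|
\frac{[x^{n-k-1}y^kz^1]\,[x^{n-k}y^k]}
{[x^{n-k-1}y^{k+1}]\,[x^{n-k}y^{k-1}z^1]}\right|.$$
The double ratios of four flags are the quotients
$M_k(x,y;z)/M_k(x,y;z')$. A telescoping product gives
\begin{equation}\label{telescope}
\frac{M_k(x,y;z)}{M_k(z,y;x)}=\prod_{a+c=n-k}T_{akc}(x,y,z).
\end{equation}
The product is nonempty when $k\le n-2$. This is how the hypothesis
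$n\ge3$ will enter.

A geodesic lamination is \emph{finite} if it has finitely many leaves.
There are only countably many finite laminations. We use the following
known facts.

\begin{thm}\label{coords}
Let $\Lambda$ be a finite maximal lamination.
\begin{enumerate}
\item The logarithms of the triple ratios of its complementary
triangles, and of the double ratios at its leaves, identify $\Hit_n$
with an open convex cone in an $N$-dimensional rational subspace. For
each closed leaf, the functions $\log(\xi_k/\xi_{k+1})$ are integer
combinations of these coordinates, and their positivity defines the
cone.
\item The triple ratios of any one complementary triangle take all
positive values.
\item Goldman's volume on $\Hit_n$ is a constant multiple of Lebesgue
measure in these coordinates.
\end{enumerate}
\end{thm}

Part (1) is the main theorem of \cite{bd14}. For (2), the only
constraints on the logarithms of the triple ratios are linear relations
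in which all triangles enter in the same way \cite[\S8]{bd17}. So any
values on one triangle can be balanced on another. For (3), Goldman's
form has constant coefficients in the coordinates of \cite{bd17}, by
Bonahon--S\"ozen--Zeybek \cite{bsz}; see also Sun--Zhang \cite{sz}. For
a finite lamination, those coordinates differ from the ones in (1) only
at the closed leaves. The difference is a function of the remaining
coordinates, because twisting translates both, and so it does not
affect the volume.

Fix one finite maximal lamination whose closed leaves form a pants
decomposition. Let $\cone\subset\re^N$ be its cone, in coordinates for
which all its triple and double ratios are Laurent monomials in
$\zeta\in\mathbb T=(\co^*)^N$. Let $Z\subset\partial$ be the dense set
of endpoints of lifts of the pants curves.

The reconstruction of a representation from its coordinates uses only
rational operations. In particular, the eigenflags of the pants curves
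are rational, since their eigenvalue ratios are monomials. We therefore
have a projective representation $\rho_\zeta$, and a flag at each point
of $Z$, all defined over the field $\re(\zeta)$. We always scale
matrices to have determinant of modulus one. Complex coordinates of
this kind are studied in \cite{mmmz}.

\begin{prop}\label{chart}
Outside sets of measure zero, $X_n$ is a finite covering of constant
degree of $\{\zeta\in\mathbb T:\log|\zeta|\in\cone\}$. The
representations over $\zeta$ are projectively conjugate to
$\rho_\zeta$, and $\vol$ is a constant multiple of the pullback of Haar
measure.
\end{prop}

\begin{proof}
The variety $X_n$ is irreducible \cite{rbc}. Over the Zariski open set
where each pants curve has distinct eigenvalues, let $\tilde X$ be the
covering obtained by ordering these eigenvalues. We claim that
$\tilde X$ is irreducible.

By Theorem \ref{coords}, each component of $\tilde X$ dominates the
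torus of ordered eigenvalues. So it suffices to show that a generic
fiber over this torus is irreducible. Such a fiber maps onto the
product of the character varieties of the pairs of pants, with generic
semisimple boundary classes. These varieties are smooth and connected
\cite{hlrv}. The fibers of this map are tori of gluing parameters, and
the claim follows.

A point of $\tilde X$ determines flags on $Z$, and hence triple and
double ratios. The Hitchin representations, with their eigenvalues in
decreasing order, are Zariski dense in $\tilde X$. Identities between
rational functions and forms therefore extend from them. We obtain a
dominant rational map $\zeta:\tilde X\to\mathbb T$ such that
$\rho_\zeta$ is the projectivization of $\rho$. By Theorem
\ref{coords}(3), the top power of Goldman's form is a constant multiple
of $\bigwedge_jd\zeta_j/\zeta_j$. Finally, almost every $\rho$ has
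exactly one ordering with $\log|\zeta|\in\cone$, namely the ordering by
decreasing modulus.
\end{proof}

\section{Limits along a generic ray}

For a nonzero Laurent polynomial $F$ and $v\in\re^N$, let $\nu_v(F)$ be
the maximum of $\langle a,v\rangle$ over the exponents $a$ occurring in
$F$. Put $\nu_v(F/G)=\nu_v(F)-\nu_v(G)$. Call $v$ \emph{irrational} if
its coordinates are linearly independent over $\mathbb Q$. In that case
a single monomial dominates each polynomial, so for nonzero rational
$f$,
\begin{equation}\label{phase}
t^{-1}\log|f(\zeta)|\longrightarrow\nu_v(f)\quad\text{as }t\to\infty,
\text{ uniformly over }\log|\zeta|=tv.
\end{equation}
For $v\in\cone$, let $\rho_t$ be the Hitchin representation with
coordinates $\zeta=e^{tv}$.

\begin{prop}\label{generic}
Almost every $v\in\cone$ is irrational and has the following property.
Let $f$ be an integer combination of the coordinates of any finite
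maximal lamination, not identically zero on $\Hit_n$. Then
$f(\rho_t)/t$ has a nonzero limit.
\end{prop}

\begin{proof}
There are countably many $f$, so we may fix one. The function $e^f$
satisfies a nonzero polynomial equation over $\re(\zeta)$. For
irrational $v$, (\ref{phase}) shows that $f(\rho_t)/t$ is bounded and
has finitely many accumulation points. It is continuous in $t$, so it
converges. The same holds for the full coordinate vector $\mathbf x$ of
the lamination.

Let $E$ be the set of irrational $v$ for which $f(\rho_t)/t\to0$ and
$\lim|\mathbf x(\rho_t)|/t<K$. Apply Theorem \ref{coords}(3) to both
laminations. For each $t$ and $\epsilon>0$, the set of $v$ with
$|\mathbf x(\rho_t)|\le Kt$ and $|f(\rho_t)|\le\epsilon t$ has measure
at most $CK^{N-1}\epsilon$, with $C$ independent of $t$. By Fatou's
lemma, the same bound holds for $E$. Since $\epsilon$ and $K$ are
arbitrary, the proposition follows.
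\end{proof}

We fix such a $v$ until the end of Section \ref{products}. We also fix
a nonprincipal ultrafilter on the positive integers $t$. Every quantity
in Section \ref{flags} now depends on $t$, through $\rho_t$, and we put
$$\nu(a)=\lim t^{-1}\log|a_t|,$$
with the limit taken along the ultrafilter. Then
$\nu(a+b)\le\max(\nu(a),\nu(b))$, with equality if $a$ and $b$ have the
same sign.

\begin{lem}\label{bounds}
Represent flags by unit multivectors, and use adapted bases of unit
vectors. As $(x,y,z)$ ranges over a compact set of distinct triples,
$\nu$ is uniformly bounded on each of the following: the determinants
$[x^ay^bz^c]$, the norms of the adapted basis matrix and its inverse,
and $p_k(z)$ and $q_k(z)$.
\end{lem}

\begin{proof}
It suffices to work near one triple. Choose $x_0,y_0\in Z$ so that the
triple lies on one side of $(x_0,y_0)$, and call its points
$z_1,z_2,z_3$ in order from $y_0$. Use a basis adapted to $(x_0,y_0)$
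and defined over $\re(\zeta)$. The entries of $U(z_i)$ are at most
those of $U(z')$, for a fixed $z'\in Z$ beyond $z_3$. So the
multivectors $U(z_i)y_0^c$ have norms with bounded $\nu$.

Put $U_{12}=U(z_1)^{-1}U(z_2)$ and $U_{23}=U(z_2)^{-1}U(z_3)$. The
determinant of the three multivectors is
$U_{12}^{-1}y_0^a\wedge y_0^b\wedge U_{23}y_0^c$. Its Laplace expansion
is a sum of products of minors of $U_{12}^{-1}$ and $U_{23}$, and all
terms have the same sign. Choose two points of $Z$ between $z_1$ and
$z_2$, and two between $z_2$ and $z_3$. Replace $U_{12}$ and $U_{23}$
by the corresponding matrices for these pairs. By the Cauchy--Binet
formula, no minor increases in absolute value. The new sum is a nonzero
rational function of $\zeta$, so (\ref{phase}) gives a lower bound for
the determinants. The upper bound is trivial.

The projection onto $y^i$ along $x^{n-i}$ has norm at most a constant
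divided by $|[x^{n-i}y^i]|$. This bounds the inverse of the adapted
basis. The entry $p_k(z)$ is a minor of $z^k$ divided by the minor
corresponding to $[z^kx^{n-k}]$, so it is bounded above. The same holds
for $q_k(z)$. The lower bounds follow from $p_kq_k\ge1$.
\end{proof}

Put $P_k=\nu(p_k)$ and $Q_k=\nu(q_k)$. These functions are finite and
monotone along each side, and $P_k+Q_k\ge0$ by (\ref{squeeze}).
Rescaling the adapted basis adds opposite constants to them.

Let $\lambda$ be a minimal geodesic lamination which is not a closed
geodesic. Its oriented leaves in $\tilde S$ form either one minimal
closed $\Gamma$-invariant set, or two such sets exchanged by reversal.
Let $\hat\lambda$ be one of these sets.

\begin{prop}\label{dichotomy}
For each $k$, one of the following holds simultaneously for all
$(x,y)\in\hat\lambda$.
\begin{itemize}
\item \emph{Regular case:} $P_k(w)\to-\infty$ as $w\to y$, and
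$Q_k(z)\to-\infty$ as $z\to x$.
\item \emph{Singular case:} $P_k=-Q_k$ is constant on
$\partial\setminus\{x,y\}$.
\end{itemize}
\end{prop}

\begin{proof}
For a box $B$, put
$$m_k(B)=\nu(\beta_k(B))\ge0,\qquad
\ell_k(B)=\nu\big(1-\beta_k(B)^{-1}\big)\le0.$$
Both functions are invariant and monotone. When a box is cut in two,
$m_k$ is the sum of its values on the pieces, and $\ell_k$ is their
maximum. By Lemma \ref{bounds}, $m_k$ is finite.

We first claim that $m_k(X\times Y)\to0$ when $X$ is fixed and $Y$
shrinks to the endpoint $y$ of a leaf. The point $y$ has trivial
stabilizer, since $\lambda$ contains no closed geodesic. Choose
distinct $g_1,g_2,\dots\in\Gamma$ which carry points far out on the
leaf back near $o$. For any $r$, once $Y$ is small, the boxes
$g_i(X\times Y)$ with $i\le r$ are disjoint. They also lie in a compact
set of geodesics which does not depend on $r$. So $r\,m_k(X\times Y)$
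is bounded independently of $r$, which proves the claim. The same holds
at $x$.

For an oriented geodesic $L$, let
$$J_k(L)=-\inf\{\ell_k(B):L\text{ lies in the interior of }B\}
\in[0,\infty].$$
This function is invariant and lower semicontinuous. By minimality, it
has a constant value $c$ on $\hat\lambda$. A geodesic which ends at
$y$, or starts at $x$, has translates converging to an element of
$\hat\lambda$. Therefore $J_k\ge c$ on every such geodesic. By a finite
covering argument, $\limsup\ell_k(X\times Y)\le-c$ as $Y$ shrinks to
$y$, and likewise as $X$ shrinks to $x$.

For $z$ and $w$ on opposite sides of $(x,y)$, (\ref{beta}) gives
$$P_k(w)+Q_k(z)\le(\ell_k+m_k)\big([x,z]\times[y,w]\big).$$
Let $a^+$ and $a^-$ be the limits of $P_k$ at $y$ along the two sides.
Suppose $a^+$ is finite. Letting $w\to y$ gives $a^++Q_k(z)\le-c$ for
every $z$ on the other side. Since $P_k+Q_k\ge0$, it follows that
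$a^++c\le a^-$. Thus $a^-$ is finite, and by symmetry $a^-+c\le a^+$.
So in all cases the two limits have a common value $a_k$, and
$$\text{either }a_k=-\infty,\quad\text{or else }c=0\text{ and }
Q_k\le-a_k\text{ everywhere}.$$
In the same way, $Q_k$ has a limit $b_k$ at $x$, and
$$\text{either }b_k=-\infty,\quad\text{or else }c=0\text{ and }
P_k\le-b_k\text{ everywhere}.$$
In particular, $a_j+b_j\le0$ for every index $j$.

A small box around $(x,y)$ is the union of four boxes with a corner at
$(x,y)$. For each of these, $\beta_k$ or $\beta_k^{-1}$ is given by
(\ref{laplace}) with $W=z^{n-k}$, and so
$1-\beta_k^{-1}\le\sum|s_J|$. Every term has $n_k(J)\ge1$. Shrinking
the box and using $a_j+b_j\le0$, we obtain $c\ge-(a_k+b_k)$.

If $c>0$, the alternatives above give $a_k=b_k=-\infty$. If $c=0$, then
$a_k+b_k=0$. In that case $a_k\le P_k\le-b_k$ and $b_k\le Q_k\le-a_k$,
so both functions are constant.
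\end{proof}

Reversing the leaves exchanges $P_k$ with $Q_{n-k}$. So $\hat\lambda$
is singular for $k$ exactly when its reverse is singular for $n-k$.

\section{Singular laminations}

We now show that the singular case does not occur. The first step is to
move an endpoint of a leaf without changing any limit at all.

\begin{lem}\label{move}
Let $(x,y)$ be a leaf of $\lambda$, with either orientation, and let
$z_0$ lie on one side. Let $w$ lie on the other side, sufficiently
close to $y$, and put $w^c=U(w)y^c$. Then
$$\nu[z_1^az_2^bw^c]=\nu[z_1^az_2^by^c]$$
for all distinct $z_1,z_2$ in the arc $[x,z_0]$ not containing $y$, and
all $a+b+c=n$.
\end{lem}

\begin{proof}
By Proposition \ref{dichotomy}, $P_j(w)+Q_j(z_0)\le0$ for every $j$
when $w$ is close to $y$. Indeed, the sum tends to $-\infty$ if $j$ is
regular, and it is exactly $0$ if $j$ is singular. By the monotonicity
of $Q_j$, every term in (\ref{laplace}) has $\nu(s_J)\le0$. These terms
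are nonnegative, so $\nu(1+\sum s_J)=0$.
\end{proof}

Recall the structure of a complementary region of $\lambda$ in
$\tilde S$ \cite{cb}. Each boundary leaf belongs to a chain of boundary
leaves $(y_j,y_{j+1})$, with a spike of the region at each vertex
$y_j$. Either the chain bounds a finite ideal polygon which embeds in
$S$, or it is infinite and covers the boundary of a crown. In the
second case $\gamma y_j=y_{j+r}$, where $r$ is the number of spikes of
the crown and $\gamma$ represents a simple closed geodesic disjoint
from $\lambda$.

Call the chain \emph{exceptional} if it is infinite and $r=1$. In that
case, let $z$ be a fixed point of $\gamma$, and consider the two
triangles $(y_{-1},y_0,z)$ and $(y_0,y_1,z)$. Otherwise, consider the
single triangle $(y_{-1},y_0,y_1)$. In both cases, no two translates of
the sides of these triangles cross.

\begin{lem}\label{turn}
There are points $\tilde y_{-1},\tilde y_0,\tilde y_1$, arbitrarily
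close to $y_{-1},y_0,y_1$, with the following properties.
\begin{enumerate}
\item After possibly reversing the numbering, each $\tilde y_j$ lies in
the open arc cut off from the region by the leaf $(y_j,y_{j+1})$.
\item When each $y_j$ is replaced by $\tilde y_j$, the triangles above
become complementary triangles of a finite maximal lamination.
\item In the exceptional case, $\tilde y_j=\gamma^j\tilde y_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a short arc $I$ orthogonal to a leaf of $\lambda$ which is not a
boundary leaf. Follow this leaf, and mark its successive intersections
with $I$. At some moment, two marks adjacent in $I$ have been crossed
in the same direction. Indeed, while the directions alternate along
$I$, a new mark between two old ones must agree with one of them. Such
a new mark occurs because half-leaves are dense in $\lambda$. The
segment of leaf joining these two marks, together with the subarc $I'$
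between them, is a simple closed curve $\eta$.

A lift of $\eta$ is a staircase, made of long segments of leaves and
short steps. All the steps go to the same side, say the left, and this
remains true if the direction of travel is reversed. The leaves
carrying consecutive segments are therefore nested. Hence a leaf which
crosses a step separates the two endpoints of the staircase. As $I$
shrinks, the segments become long and the staircases are uniform
quasi-geodesics.

When $I$ is short, lifts of $I'$ meet our region only far out in its
spikes. Every spike is crossed by one of them, again by the density of
half-leaves. Walk out the spike at $y_j$ to the first staircase, turn
left along it, and let $\tilde y_j$ be the endpoint reached. After the
step, the staircase continues almost in the direction of $y_j$, so
$\tilde y_j$ is close to $y_j$. It lies beyond the left side of the
spike. This proves (1), and the construction is equivariant, which
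proves (3).

Let $D$ be the lift of the left Dehn twist about $\eta$ which fixes the
core of the region. Then $D^i(y_j)\to\tilde y_j$ as $i\to\infty$. In
the exceptional case, $D$ commutes with $\gamma$ and fixes $z$. The
images of our triangles under $D^i$ have translates which do not cross.
Since crossing is an open condition, the same holds for the limiting
triangles. Their sides spiral onto the closed geodesics of $\eta$ and,
in the exceptional case, of $\gamma$. They therefore generate a finite
lamination, which we complete to a finite maximal one.
\end{proof}

\begin{prop}\label{regular}
Let $n\ge3$, and let $(x,y)$ be an oriented leaf of a minimal geodesic
lamination, possibly a simple closed geodesic. Then
$P_k(w)\to-\infty$ as $w\to y$, for every $k$.
\end{prop}

\begin{proof}
Suppose first that $(x,y)$ is the axis of a simple closed curve
$\gamma$. This curve is a leaf of some finite maximal lamination. By
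Proposition \ref{generic}, $\nu(\xi_k/\xi_{k+1})>0$ for
$\rho_t(\gamma)$. Replacing $w$ by $\gamma w$ lowers $P_k(w)$ by this
amount, and the assertion follows from monotonicity.

In the remaining case, suppose that $\hat\lambda$ is singular for $k$.
Since $n\ge3$, we may assume $k\le n-2$, after reversing $\hat\lambda$
if necessary. Choose a boundary leaf $(y_{-1},y_0)\in\hat\lambda$. The
next leaf $(y_1,y_0)$ of its chain is forward asymptotic to it, and so
also belongs to $\hat\lambda$.

Take a basis adapted to $(y_{-1},y_0)$. Its image under $V(y_1)$ is
adapted to $(y_1,y_0)$, and it defines the same multivectors $y_0^i$.
In the second basis, the upper unipotent matrix taking $y_1$ to
$y_{-1}$ is $V(y_1)^{-1}$. Its $(k,k+1)$ entry has the same absolute
value as that of $V(y_1)$. So the constant $Q_k$ is the same for the
two leaves. By (\ref{squeeze}) and Proposition \ref{dichotomy},
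\begin{equation}\label{relation}
\nu\left(\frac{M_k(y_{-1},y_0;z')}{M_k(y_1,y_0;z'')}\right)=0
\end{equation}
for all $z'\ne y_{-1},y_0$ and $z''\ne y_1,y_0$. The quotient does not
depend on the multivectors chosen to represent the flags. We take
$(z',z'')=(y_1,y_{-1})$ in the non-exceptional case, and $z'=z''=z$ in
the exceptional case.

Now replace the points $y_j$ by the points $\tilde y_j$ of Lemma
\ref{turn}, one at a time. When $y_j$ moves across the leaf
$(y_j,y_{j+1})$, all the other points lie in the closure of the
opposite side, and stay a definite distance from $y_j$. By Lemma
\ref{move}, no determinant in (\ref{relation}) changes its value of
$\nu$. Thus (\ref{relation}) holds for the perturbed points. Let $f$ be
the logarithm of the perturbed quotient.

In the non-exceptional case, (\ref{telescope}) gives
$$f=\sum_{a+c=n-k}\log T_{akc}(\tilde y_{-1},\tilde y_0,\tilde y_1).$$
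The sum is nonempty, so $f$ is not identically zero on $\Hit_n$, by
Theorem \ref{coords}(2).

In the exceptional case, (\ref{telescope}) expresses $f$ as the
logarithm of a double ratio along the leaf $(z,\tilde y_0)$, plus an
integer combination of logarithms of triple ratios of the two adjacent
triangles. At a Fuchsian representation, the triple ratios equal $1$.
The double ratio is then the classical cross ratio of
$z,\gamma^{-1}\tilde y_0,\tilde y_0,\gamma\tilde y_0$, and its
logarithm is plus or minus the length of $\gamma$. Again $f$ is not
identically zero.

In both cases $f(\rho_t)/t\to0$ along the ultrafilter. This contradicts
Proposition \ref{generic}.
\end{proof}

\section{Estimates for matrix products}\label{products}

To pass to complex parameters, we use a simple form of the avalanche
principle of Goldstein--Schlag \cite{gs}; see also \cite{dk}. It plays
the part of the ODE estimate in \cite{loftin07}.

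\begin{lem}\label{avalanche}
Let $0<\epsilon\le1$ and $0<\kappa\le\epsilon^2/32$. Suppose invertible
complex matrices $A_1,\dots,A_r$ satisfy
$$\sigma_2(A_j)\le\kappa\,\sigma_1(A_j),\qquad
\|A_jA_{j+1}\|\ge\epsilon\,\|A_j\|\,\|A_{j+1}\|.$$
Then $(\sigma_1/\sigma_2)(A_1\cdots A_r)\ge(\epsilon^2/16\kappa)^r$.
\end{lem}

\begin{proof}
Normalize $\|A_j\|=1$. Write $A_j=a_jb_j^*+E_j$, where $a_j,b_j$ are
unit vectors, $\|E_j\|\le\kappa$, and the image of $E_j$ is orthogonal
to $a_j$. Then $|b_j^*a_{j+1}|\ge\epsilon-3\kappa\ge0.9\epsilon$.

Let $u$ be a unit vector with $|b_{j+1}^*u|\ge\epsilon/4$. Then
$\|A_{j+1}u\|\ge\epsilon/4$. The unit vector $u'$ in the direction of
$A_{j+1}u$ has component at most $4\kappa/\epsilon\le\epsilon/8$
orthogonal to $a_{j+1}$. Hence $|b_j^*u'|\ge\epsilon/4$. Starting from
$u=b_r$, we get $\|A_1\cdots A_r\|\ge(\epsilon/4)^r$. On the other
hand, $\|\wedge^2(A_1\cdots A_r)\|\le\kappa^r$. Now use
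$\sigma_1/\sigma_2=\|A\|^2/\|\wedge^2A\|$.
\end{proof}

\begin{thm}\label{rays}
Let $n\ge3$. For almost every $v\in\cone$ there are $c,t_0>0$ with the
following property. If $t\ge t_0$, and $\zeta\in\mathbb T$ is any point
with $\log|\zeta|=tv$, then $\rho_\zeta$ is simple Borel Anosov, and
$$\log\frac{\xi_k(\rho_\zeta(\gamma))}{\xi_{k+1}(\rho_\zeta(\gamma))}
\ge ct\,|\gamma|$$
for every simple closed curve $\gamma$ and every $k$.
\end{thm}

\begin{proof}
Take $v$ as in Proposition \ref{generic}. For a unit tangent vector $u$
of $\tilde S$, let $u_s$ be its image under the geodesic flow. Let
$z(u)$ be the endpoint of the ray perpendicular to $u$ on the left. For
$\rho_t$, let $F(u)$ be a basis adapted to the geodesic through $u$,
normalized by $|\det F(u)|=1$ and $p_k(z(u))=1$ for all $k$. This frame
is equivariant up to the signs of its vectors. We have
$$F(u_s)=F(u)\operatorname{diag}(d_1,\dots,d_n),\qquad
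|d_k/d_{k+1}|=p_k(z(u_s))^{-1},$$
where $p_k$ is computed in the basis $F(u)$. For $s\ge0$, the moduli
$|d_i|$ are therefore in decreasing order. The numbers $\nu(d_i)$ are
additive along the geodesic, and so is
$$G_k(u,s)=\nu(d_k/d_{k+1})\ge0.$$

Suppose $\gamma o$ and $\gamma'o$ lie within $r_0$ of the base points
of $u$ and $u_s$. Up to the signs of the $d_i$,
$$\rho_t(\gamma^{-1}\gamma')=F(\gamma^{-1}u)
\operatorname{diag}(d_i)\,F(\gamma'^{-1}u_s)^{-1}.$$
By Lemma \ref{bounds}, there is a constant $C$, depending only on $v$,
such that
\begin{equation}\label{cartan}
\big|\nu\big(\sigma_i(\rho_t(\gamma^{-1}\gamma'))\big)-\nu(d_i)\big|
\le C.
\end{equation}
The same $\gamma,\gamma'$ can be used for all $u'$ near $u$. Thus
$G_k(u',s)\ge G_k(u,s)-4C$ for such $u'$.

Let $\mathcal S$ be the closure of the set of vectors tangent to lifts
of simple closed geodesics. It is compact modulo $\Gamma$. Every
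forward orbit in $\mathcal S$ accumulates on a leaf of a minimal
lamination, and along such a leaf $G_k(u,s)\to\infty$, by Proposition
\ref{regular}. The last inequality and the additivity of $G_k$ now show
that $G_k(u,s)\to\infty$ for every $u\in\mathcal S$. Using that
inequality once more, with compactness, we find $L>0$ such that
$$G_k(u,L)\ge6nC+2C+5\qquad\text{for all }u\in\mathcal S
\text{ and all }k.$$

Given $u\in\mathcal S$, choose $\alpha_j\in\Gamma$ with $\alpha_jo$
within $r_0$ of the base point of $u_{jL}$. Put
$g_j=\alpha_j^{-1}\alpha_{j+1}$. These elements lie in a finite set
which does not depend on $u$. Write
$\mathsf s_k(\gamma)=\nu(\|\wedge^k\rho_t(\gamma)\|)$. By
(\ref{cartan}),
$$\nu\Big(\frac{\sigma_k}{\sigma_{k+1}}(\rho_t(g_j))\Big)\ge6nC+5,\qquad
\mathsf s_k(g_jg_{j+1})\ge\mathsf s_k(g_j)+\mathsf s_k(g_{j+1})-3nC.$$

Up to the normalization of the determinant, the entries of
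$\wedge^k\rho_\zeta(\gamma)$ are rational functions of $\zeta$. So by
(\ref{phase}),
$$t^{-1}\log\|\wedge^k\rho_\zeta(\gamma)\|\longrightarrow
\mathsf s_k(\gamma)\qquad\text{uniformly over }\log|\zeta|=tv.$$
Only finitely many group elements occur in the inequalities above.
Hence, for all large $t$ and all such $\zeta$, Lemma \ref{avalanche}
applies to $A_j=\wedge^k\rho_\zeta(g_j)$, with
$\epsilon=e^{-(3nC+1)t}$ and $\kappa=e^{-2t}\epsilon^2$. It gives
$$\log\frac{\sigma_k}{\sigma_{k+1}}
\big(\rho_\zeta(\alpha_i^{-1}\alpha_j)\big)\ge t\,(j-i)\qquad(i<j).$$
Any orbit point within $r_0$ of the geodesic is at bounded distance
from some $\alpha_jo$, so (\ref{simple-def}) follows. Finally, apply
the estimate along the axis of a simple closed curve $\gamma$, to high
powers of $\gamma$. This gives the bound on eigenvalues, with $c=1/L$.
\end{proof}

\section{Volume estimates}

It remains to compare the sets $B_R$ with the coordinates
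$\log|\zeta|$. Each function $|\tr\rho_\zeta(\gamma_i)|^n$ is the
modulus of a quotient $F_i/G_i$ of Laurent polynomials. Put
$$H(v)=\max\big(0,\ \max_i\tfrac1n\,\nu_v(F_i/G_i)\big).$$
This function is continuous and homogeneous of degree one. For
irrational $v$, (\ref{phase}) gives $h(\rho_\zeta)/t\to H(v)$,
uniformly over $\log|\zeta|=tv$.

\begin{lem}\label{tail}
There is a constant $K$ such that $|v|\le KH(v)$ on $\cone$, and such
that the Haar measure of
$$\{\zeta:\ \log|\zeta|\in\cone,\ \ \big|\log|\zeta|\big|\ge2KR,\ \
h(\rho_\zeta)\le R\}$$
is bounded independently of $R$.
\end{lem}

\begin{proof}
In trace coordinates, the Hitchin representations form a closed
semialgebraic set, on which the functions $\zeta_j^{\pm1}$ are
continuous and semialgebraic. Such functions grow at most polynomially
\cite[Proposition 2.6.2]{bcr}. Hence $|tv|\le K(1+h(\rho_t))$ for some
$K$. Letting $t\to\infty$ gives the first assertion for irrational $v$,
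and continuity gives it in general.

On the compact torus $\log|\zeta|=v$, we have
$|G_i|\le Ce^{\nu_v(G_i)}$. Also $e^{-\nu_v(F_i)}F_i$ is a
trigonometric polynomial of bounded degree, with one coefficient
bounded away from zero. By the Remez inequality, its modulus is at most
$\eta$ on a set of measure at most $C\eta^a$, where $C,a>0$ do not
depend on $v$. Apply this to the index $i$ which realizes $H(v)$. For
$v\in\cone$, it shows that $h(\rho_\zeta)\le H(v)/2$ on a subset of the
torus of measure at most $Ce^{-a'|v|}$, for some $a'>0$.

If $|v|\ge2KR$, then $R\le H(v)/2$. So the measure in question is at
most $C\int_{\re^N}e^{-a'|v|}\,dv$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{chart}, we may compute volumes with Haar measure on
$\mathbb T$. Write $\zeta=e^{Rv+i\theta}$, with $v\in\cone$ and
$\theta\in(\re/2\pi\mathbb Z)^N$. The measure is then a constant
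multiple of $R^Ndv\,d\theta$. By Lemma \ref{tail}, the region
$|v|\ge2K$ contributes only a bounded amount to $\vol(B_R)$.

For almost every $v$, the indicator function of $B_R$ converges,
uniformly in $\theta$, to that of
$$\mathcal P=\{v\in\cone:H(v)<1\}.$$
This set is bounded, open and nonempty. By dominated convergence,
$R^{-N}\vol(B_R)$ tends to a positive constant times the measure of
$\mathcal P$.

By Theorem \ref{rays}, for almost every $v$, the representation
$\rho_\zeta$ is simple Borel Anosov for all $\theta$ once $R$ is large.
So $R^{-N}\vol(\Omega_n\cap B_R)$ has the same limit. Finally, given
$\delta$, choose $c>0$ so that the eigenvalue bound of Theorem
\ref{rays} holds with this $c$ on a subset of $\mathcal P$ of relative
measure greater than $1-\delta$. Fatou's lemma then gives the last
assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main-cor}]
The first assertion follows from Theorem \ref{main} and
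\cite[Proposition 1.2]{tw}.

For the second we use a standard argument; compare \cite{gw}. If
$\rho\in\Omega_n$, then $\rho(\gamma)$ has translation length at least
$c|\gamma|$ for every simple $\gamma$. On a Riemann surface $\Sigma$,
take an annulus of modulus $1/\operatorname{Ext}_\Sigma(\gamma)$
homotopic to $\gamma$. It shows that every equivariant map has energy
at least $c^2|\gamma|^2/(2\operatorname{Ext}_\Sigma(\gamma))$. Since
$|\gamma|^2$ is comparable to $\operatorname{Ext}_S(\gamma)$,
Kerckhoff's formula \cite{kerckhoff} shows that the energy tends to
infinity with the Teichm\"uller distance from $S$ to $\Sigma$. The
energy function therefore attains its minimum. For irreducible $\rho$,
the harmonic map at a minimum exists \cite{corlette} and is weakly
conformal \cite{sy}.
\end{proof}

\end{document}
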